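\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tg}{\tilde{\mathfrak{g}}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
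\DeclareMathOperator{\Ad}{Ad}

\numberwithin{equation}{section}

\begin{document}

\title[Polynomial growth of linear pro-$p$ groups]{A polynomial growth theorem for pro-$p$ subgroups of $GL_n$ over profinite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq 5$ and let $G$ be a finitely generated closed pro-$p$ subgroup of $GL_n(A)$, where $A$ is any commutative profinite ring. We show that the dimensions of the factors of the lower $p$-series of $G$ grow at most polynomially, with a bound depending only on $p$, $n$ and the number of generators. The same holds for the Zassenhaus series and for the ranks of the lower central factors.
\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\m_A)$ be a complete local Noetherian ring with finite residue field of odd characteristic $p$. The lower $p$-series of the kernel of $SL_n(A)\to SL_n(A/\m_A)$ is its congruence filtration. The dimensions of its factors are therefore governed by the Hilbert function of $A$ and grow polynomially (see Lubotzky and Shalev \cite{LS}), whereas for a non-abelian free pro-$p$ group they grow exponentially.

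Does polynomial growth persist for \emph{every} finitely generated closed subgroup? The Hilbert function alone gives no upper bound here, because an element lying very deep in the congruence filtration need not lie deep in the lower $p$-series of the subgroup. We answer the question affirmatively for $p\geq5$.

Subgroups of profinite groups will be closed, and generation will be topological. If $M$ is a normal subgroup of a pro-$p$ group $G$, put
\[
M_{(0)}:=M,\qquad M_{(k+1)}:=M_{(k)}^{\,p}\,[M_{(k)},G].
\]
Thus $G_{(k)}$ is the $(k+1)$-st term of the lower $p$-series of $G$.

\begin{mainthm}
Let $p\geq 5$ be a prime and let $n,d\geq1$. There is an integer $e=e(p,n,d)$ with the following property. Assume that:
\begin{itemize}
\item $A$ is a commutative profinite ring, and $G$ is a closed pro-$p$ subgroup of $GL_n(A)$ generated by $d$ elements.
\item $M$ is the normal closure in $G$ of $r\geq1$ elements.
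\end{itemize}
Then $\log_p|M:M_{(k)}|\leq (r+k)^e$ for all $k\geq1$. In particular,
\[
\log_p|G:G_{(k)}|\leq (d+k)^e .
\]
\end{mainthm}

As an application, the largest nilpotent quotient of $G$ of class at most $k$ has rank at most $(d+k)^e$, and the graded algebra of $\F_p[[G]]$ has growth at most $\exp(O(k^{\alpha}))$ for some $\alpha<1$. (See Remark \ref{application}.)

The article is arranged as follows. In section 2 we turn the inequality of the theorem into a property of normal sections, called tameness, and show that it passes to extensions and subdirect products. This is the reason for allowing arbitrary $M$. In section 3 we show that a sufficiently deep congruence subgroup of a Zariski dense subgroup of a simple group is tame. The main point is to weight the generators of a trace ring so that the resulting filtration matches that of $\Z_p[[G]]$ up to one fixed denominator. Section 4 completes the proof by an induction on the dimension of the Zariski closure and on Krull dimension.

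The closest earlier work concerns the qualitative conjecture of Lubotzky and Shalev that such a group $G$ is never non-abelian free. Zubkov \cite{zubkov} proved this for $n=2$ and $p$ odd, and Ben-Ezra and Zelmanov \cite{BZ} treated $n=2$ in characteristic $2$. Barnea and Larsen \cite{BL} proved it over local fields. Zelmanov announced a pro-$p$ identity for $p$ large compared with $n$, using the theory of polynomial identities (see \cite{zelmanov}). An identity does not imply polynomial growth: free soluble groups of derived length three already grow faster than any polynomial \cite{petrogradsky}. To our knowledge no polynomial bound was known for general $n$ over rings of Krull dimension greater than one.

Several ideas in section 3 come from Pink's work over local fields \cite{pink}: descent to the adjoint trace field, lifting commutators to the simply connected cover, and producing congruence subgroups by successive approximation. For $GL_2$ over rings of higher dimension, congruence subgroups are produced by Bella\"iche \cite{bellaiche} and by Conti, Lang and Medvedovsky \cite{CLM}. The use of alternating polynomials to absorb traces is due to Razmyslov (see \cite{rowen}). Our argument does not cover the primes $2$ and $3$; see Remark \ref{limits}.

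\section{Tame normal sections}

Let $G$ be a pro-$p$ group generated by $x_1,\dots,x_d$, and let $\MM$ be the maximal ideal of $\Z_p[[G]]$. A \emph{word} means a possibly empty product of the elements $y_i:=x_i-1$, and $|w|$ is the length of the word $w$. Then $\MM^k$ is the closed additive span of the elements $p^iw$ with $i+|w|\geq k$.

Write $s_q$ for the standard polynomial of degree $q$. By the Amitsur--Levitzki theorem, $s_{2n}$ vanishes on $n\times n$ matrices over a commutative ring. We need Shirshov's height theorem in the following form (see \cite[Chapter 4]{rowen}).

\begin{theorem}\label{shirshov}
Given $d$ and $q$, there is an integer $h$ with the following property. In any ring generated by $y_1,\dots,y_d$ and satisfying $s_q=0$, every word $w$ is a $\Z$-linear combination of words $v_1^{a_1}\cdots v_h^{a_h}$ of length $|w|$, where the $v_i$ are words of length at most $q$.
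\end{theorem}

\begin{lemma}\label{modules}
Let $S$ be a profinite $\Z_p[[G]]$-module generated by $r$ elements. Suppose that $\Z[G]$ acts on $S$ through a ring satisfying $s_q=0$. Then
\[
\log_p|S/\MM^kS|\leq r(k+1)^e\qquad (k\geq1),
\]
where $e$ depends only on $d$ and $q$.
\end{lemma}

\begin{proof}
The quotient is killed by $p^k$ and by all words of length at least $k$. By Theorem \ref{shirshov} it is generated as an abelian group by at most $r(d+1)^{qh}k^h$ elements.
\end{proof}

A \emph{normal section} of $G$ is a quotient $S=M/M'$ of normal subgroups of $G$, with its $G$-action. The series $S_{(k)}$ is formed in $G/M'$. Call a normal section $N/N'$ \emph{tame} if there is an exponent $e$ such that
\[
\log_p|S|\leq (r+k)^e\qquad(r,k\geq1)
\]
for every normal section $S=M/M'$ with $N'\leq M'\leq M\leq N$ that is normally generated by $r$ elements and has $S_{(k)}=1$. Tameness depends only on $N/N'$ as a group with $G$-action, and it passes to $G$-stable normal subgroups and to quotients by them. A group is \emph{tame} if it is tame as a section of itself.

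\begin{proposition}\label{closure}
Let $G$ be as above.
\begin{enumerate}[(i)]
\item An abelian normal section on which $\Z[G]$ acts through a ring satisfying a standard identity is tame. In particular, central sections are tame.
\item If $N/N'$ and $N'/N''$ are tame, then so is $N/N''$.
\item If $G/N_1$ and $G/N_2$ are tame, then so is $G/(N_1\cap N_2)$.
\item If an open normal subgroup $H$ is a tame group, then $G$ is tame. Its exponent is bounded in terms of $d$, $|G:H|$ and the exponent for $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from Lemma \ref{modules}.

For (ii), let $S=M/M'$ lie between $N''$ and $N$, be normally generated by $r$ elements, and have $S_{(k)}=1$. Let $T$ be the image of $M\cap N'$ in $S$. Then
\[
S/T\cong MN'/M'N',\qquad T\cong (M\cap N')/(M'\cap N').
\]
Thus $|S/T|=p^a$ with $a$ polynomially bounded in $r+k$.

Choose $u_1,\dots,u_a\in S$ lifting the generators of a power-commutator presentation of $S/T$. Consider the elements $u_i^p$, $[u_i,u_j]$ $(i<j)$, $x_lu_ix_l^{-1}$, and the $r$ normal generators of $S$. Write each as a normal-form product of the $u_i$ times an element of $T$. Let $T'$ be the normal closure of these elements of $T$, of which there are at most $a^2+da+r$. In $S/T'$ the $u_i$ generate a $G$-stable subgroup of order at most $p^a$ containing the normal generators. Hence $T'=T$. Since $T_{(k)}=1$ and $N'/N''$ is tame, $\log_p|T|$ is polynomially bounded in $a^2+da+r+k$, and so in $r+k$.

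Part (iii) follows from (ii), because $N_1/(N_1\cap N_2)\cong N_1N_2/N_2$.

For (iv), a section of $H$ normally generated in $G$ by $r$ elements is normally generated in $H$ by $r|G:H|$ elements. Its series relative to $H$ is contained in its series relative to $G$. So $H$ is a tame section of $G$, and we apply (ii).
\end{proof}

\section{Dense subgroups of simple groups}

From now on $p\geq5$. A \emph{coefficient ring} is a complete local Noetherian domain with finite residue field of characteristic $p$. Finitely generated modules over it carry their adic topology. They are compact, linear maps between them are continuous, and submodules are closed and carry the induced topology.

Let $A$ be a coefficient ring inside an algebraically closed field $\Omega$. We say that $\rho:G\to GL_n(\Omega)$ is \emph{continuous over $A$} if its matrix entries are continuous functions from $G$ to a finitely generated $A$-submodule of $\Omega$. Polynomials in the entries are again functions of this kind. Consequently Zariski closed sets have closed preimage in $G$, and the composite of $\rho$ with any algebraic representation of the Zariski closure of $\rho(G)$ is continuous over $A$.

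Such a $\rho$ extends continuously to a homomorphism from $\Z_p[[G]]$ to the finite $A$-algebra $A[\rho(G)]$. The integral closure $\overline A$ of $A$ in $\Omega$ is local. If $\theta\in\MM$ then $\rho(\theta)$ is topologically nilpotent, so its eigenvalues lie in the maximal ideal of $\overline A$. Call a prime of $\overline A$ \emph{unipotent} if it contains $p$ and all eigenvalues of all $\rho(g)-1$ with $g\in G$. We say that $\rho$ is \emph{tight over $A$} if it is continuous over $A$ and the maximal ideal is the only unipotent prime.

Let $\GG$ be a connected adjoint simple group over $\Omega$, with simply connected cover $\tG$. Let $\g$ and $\tg$ be their Lie algebras. Write $\fz$ for the kernel and $V$ for the image of $\tg\to\g$, and put $m:=\dim V$. We use the following standard facts (see \cite{hogeweij} and \cite[section 1]{pink}).

\begin{theorem}\label{lie}
Suppose that $\Omega$ has characteristic $0$ or at least $5$.
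\begin{itemize}
\item The representation $V$ is irreducible, $\GG\to SL(V)$ is a closed immersion, and $\g$ has no non-zero $\GG$-fixed vector.
\item We have $\fz=0$ unless $\GG$ has type $A_{l-1}$ and the characteristic is a prime dividing $l$. In that case $\fz$ is a trivial module of dimension one and $0\to\fz\to\tg\to V\to0$ does not split.
\end{itemize}
\end{theorem}

Call $\rho:G\to GL(V)$ \emph{basic} if the Zariski closure of its image is $\GG$. The aim of this section is the following result. A \emph{lattice} in a vector space over the fraction field of a domain $C$ means a finitely generated $C$-submodule that spans the space.

\begin{theorem}\label{deep}
Let $\rho$ be basic and continuous over $A$, and identify $G$ with $\rho(G)$. There are a normal coefficient ring $C\subseteq\Omega$, with fraction field $K$, and a basis of $V$ such that:
\begin{enumerate}[(i)]
\item $\Lambda:=C[G]$ is a lattice in $\Mat_m(K)$, and $\rho$ is tight over $C$.
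\item If $\rho$ is tight over $A$, then $\dim C=\dim A$.
\item For some non-zero $b\in\m_C$, the subgroup $G\cap(1+b\Lambda)$ is a tame normal section of $G$.
\end{enumerate}
\end{theorem}

Here and below, $C[G]$ denotes the $C$-span of $G$ in the matrix algebra, and we regard words as matrices through $\rho$.

\subsection{Construction of the ring $C$}

For a word $v$ with $1\leq|v|\leq2m$ and for $1\leq j\leq m^2$, let $t_{v,j}$ be the coefficient of $z^j$ in $\det(1+zv)^m$. This polynomial is the determinant of left multiplication by $1+zv$ on $\End V$. Give $t_{v,j}$ weight $j|v|$, and give $p$ weight $1$.

The $t_{v,j}$ lie in the maximal ideal of $\overline A$. Replacing $A$ by a finite extension changes neither $\overline A$ nor $\dim A$, so we may assume that they lie in $\m_A$. Let $C_0\subseteq A$ be the closed subring they generate. It is a quotient of a power series ring over $\Z_p$ in finitely many variables, and so is a coefficient ring. Let $\Lambda_0$ be the $C_0$-span of all words.

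By the Cayley--Hamilton theorem,
\[
v^{m^2}+\sum_{j\geq1}(-1)^jt_{v,j}\,v^{m^2-j}=0 .
\]
This relation is homogeneous when words are weighted by length. Together with Theorem \ref{shirshov}, it gives an integer $s$ with the following property:
\begin{equation}\label{reduction}
\parbox{0.82\textwidth}{every word $w$ is a $\Z$-linear combination of products $\mu u$, where $u$ is a word with $|u|\leq s$ and $\mu$ is a monomial in the $t_{v,j}$ of weight $|w|-|u|$.}
\end{equation}
Thus $\Lambda_0$ is finite over $C_0$. It is therefore compact, and its adic topology is the one induced from $A[G]$. Since it contains the $x_i$ it contains $G$, and $\rho$ is continuous over $C_0$.

By Burnside's theorem $\Lambda_0$ spans $\End V$ over $\Omega$. Hence $D:=\operatorname{Frac}(C_0)\Lambda_0$ is a finite dimensional prime algebra, and so is simple. Its centre $K\subseteq\Omega$ is finite over $\operatorname{Frac}(C_0)$, and $D\otimes_K\Omega=\End V$. Since $G\subseteq D^\times$, its Zariski closure $\GG$ is defined over $K$, with $G\subseteq\GG(K)$. Then $\tG$, $\tg$, $\fz$ and $V$ are defined over $K$ too, and we use the same letters for their $K$-forms. In a $K$-basis of $V$ we have $D=\Mat_m(K)$.

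Let $C$ be the integral closure of $C_0$ in $K$. By Nagata's finiteness theorem for complete local domains it is finite over $C_0$, and so it is a coefficient ring. The algebra $\Lambda=C\Lambda_0$ is a lattice in $\Mat_m(K)$.

\begin{proof}[Proof of Theorem \ref{deep}(i) and (ii)]
Let $\fq$ be a unipotent prime of $\overline C$. Choose a valuation ring $O$ of $\Omega$ containing $\overline C$ with centre $\fq$. The finite $O$-algebra $O\Lambda$ stabilises a finitely generated, hence free, $O$-submodule spanning $\Omega^m$. On its reduction every element of $G$ is unipotent. By Kolchin's theorem every non-empty word is nilpotent there, so all $t_{v,j}$ lie in $\fq$. Hence $\fq$ contains $\m_{C_0}$ and is maximal. This proves (i).

A prime of $\overline A$ containing $\m_{C_0}$ contains the maximal ideal of $\overline{C_0}$, and so is unipotent. If $\rho$ is tight over $A$, it follows that $A/\m_{C_0}A$ is Artinian, hence finite. By the complete form of Nakayama's lemma, $A$ is finite over $C_0$. Thus $\dim A=\dim C_0=\dim C$.
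\end{proof}

Let $\fa_k$ be the ideal of $C$ generated by the monomials in $p$ and the $t_{v,j}$ of weight at least $k$. Then $\fa_0=C$ and $\fa_i\fa_j\subseteq\fa_{i+j}$. The ideal $\fa_1$ is open and proper, and the $\fa_k$ tend to zero. Also $\fa_1\neq0$, because $G$ is infinite.

\begin{proposition}\label{matching}
There is a non-zero $a\in C$ such that, for all $k\geq0$,
\[
a\,\rho(\MM^k)\subseteq\fa_k\Lambda\qquad\text{and}\qquad a\,\fa_k\Lambda\subseteq\rho(\MM^k).
\]
\end{proposition}

\begin{proof}
By \eqref{reduction}, any non-zero $a\in\fa_s$ satisfies the first inclusion.

For the second, put $N=m^2$ and consider the Capelli polynomial
\[
f(u_1,\dots,u_N;z_0,\dots,z_N):=\sum_{\sigma\in S_N}\operatorname{sgn}(\sigma)\,z_0u_{\sigma(1)}z_1\cdots u_{\sigma(N)}z_N .
\]
It is multilinear and is not an identity of $m\times m$ matrices. Let $E_k$ be the additive span of its values on tuples of words of total length at least $k$. Then $E_0\neq0$ and $E_k\subseteq\rho(\MM^k)$. Since $f$ is alternating in $N=\dim\End V$ variables,
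\[
f\big((1+zv)u_1,\dots,(1+zv)u_N;z_0,\dots,z_N\big)=\det(1+zv)^m\,f(u_1,\dots,u_N;z_0,\dots,z_N).
\]
Comparing coefficients of $z^j$ gives $t_{v,j}E_k\subseteq E_{k+j|v|}$.

It follows that $\mu E_0\subseteq\rho(\MM^k)$ for every monomial $\mu$ in $p$ and the $t_{v,j}$ of weight at least $k$. As $\rho(\MM^k)$ is closed, we get $\mu C_0E_0\subseteq\rho(\MM^k)$. Now $C_0E_0$ is a non-zero two-sided ideal of $\Lambda_0$. It therefore spans the simple algebra $D$ over $\operatorname{Frac}(C_0)$, and so contains $a\Lambda$ for some non-zero $a\in C_0$. This gives the second inclusion. The product of the two choices of $a$ satisfies both.
\end{proof}

\subsection{The action on the simply connected cover}

We transfer the two inclusions of Proposition \ref{matching} to other representations.

\begin{lemma}\label{upper}
Let $W$ be an algebraic representation of $\GG$ over $K$. There are a $G$-stable lattice $L\subseteq W$ and a non-zero $a\in C$ such that $a\,\MM^kL\subseteq\fa_kL$ for all $k$.
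\end{lemma}

\begin{proof}
For $W=V$ this follows from Proposition \ref{matching}. The property clearly passes to direct sums and quotients. For a subrepresentation $W'$, take $L\cap W'$, apply a $K$-linear projection $W\to W'$, and clear its denominators. The property passes to tensor products because
\[
(x-1)(u\otimes u')=(x-1)u\otimes xu'+u\otimes(x-1)u'
\]
gives $\MM^k(L\otimes L')\subseteq\sum_{i+j=k}\MM^iL\otimes\MM^jL'$ inside $W\otimes_KW'$. Finally, $\GG$ is a closed subgroup of $SL(V)$, so every representation is a subquotient of a sum of tensor powers of $V$.
\end{proof}

\begin{lemma}\label{lower}
Regard $\Hom(V,\tg)$ as the space of endomorphisms of $\tg$ killing $\fz$. It contains a lattice $\mathcal H$ such that, for all $k$, the image of $\MM^k$ in $\End\tg$ contains $\fa_k\mathcal H$.
\end{lemma}

\begin{proof}
If $\fz=0$ this is Proposition \ref{matching}. Otherwise $K$ has characteristic $p$, so $\MM$ kills $\fz$. By Proposition \ref{matching} there is $\theta_1\in\MM$ acting on $V$ as a non-zero scalar.

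The $K$-span of $G$ in $\End\tg$ maps onto $\End V\times\End\fz$. It is not semisimple, since $\tg$ is non-split. Its radical is thus a non-zero $\End V$-submodule of $\Hom(V,\fz)$, and so equals $\Hom(V,\fz)$. The span is therefore the full stabiliser of $\fz$, and contains the upper triangular matrices of size $m+1$ in a suitable basis. We have
\[
s_{2m}(e_{11},e_{12},e_{22},\dots,e_{mm},e_{m,m+1})=e_{1,m+1}\neq0 .
\]
By multilinearity, some $\theta_2=s_{2m}(g_1,\dots,g_{2m})$ with $g_i\in G$ is non-zero on $\tg$. It is zero on both $V$ and $\fz$.

Thus $\theta_1$ and $\theta_2$ induce maps $V\to\tg$ whose images together span $\tg$. Take $\mathcal H:=a(\theta_1\Lambda+\theta_2\Lambda)$, with $a$ as in Proposition \ref{matching}. Then $\fa_k\mathcal H$ lies in the image of $\theta_1\MM^k+\theta_2\MM^k$.
\end{proof}

Choose a closed embedding of $\tG$ in a special linear group over $K$, and let $\B$ be the linear span of $\tG$ in the matrix algebra. This is a $K$-algebra containing $\tg$. The scheme-theoretic centre of $\tG$ acts trivially on $\B$ by conjugation, so $\GG$ acts on $\B$ by algebra automorphisms. We write ${}^xh$ for this action, and $\theta\cdot X$ for the resulting action of $\theta\in\Z_p[[G]]$.

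Take $L\subseteq\B$ and $a$ as in Lemma \ref{upper}. Multiplying $L$ by a scalar, we may assume $LL\subseteq aL$. Put
\[
L_k:=\sum_{i+j=k}\fa_i\,(\MM^j\cdot L).
\]
Then $\fa_kL\subseteq L_k\subseteq a^{-1}\fa_kL$, and hence
\begin{equation}\label{filtration}
\MM\cdot L_k+\fa_1L_k\subseteq L_{k+1},\qquad LL_k+L_kL\subseteq L_k .
\end{equation}
For an ideal $J\subseteq\fa_1$, define
\[
\Gamma_k(J):=\tG(K)\cap(1+JL_k).
\]
These are compact $G$-stable pro-$p$ groups, and they tend to $1$ as $k\to\infty$.

Fix a $K$-linear projection $\pi:\B\to\tg$. Let $\lambda_1,\dots,\lambda_m$ be the coordinates of the composite $\B\to\tg\to V$. Since $\tG\to\GG$ is a central isogeny, the map $\tilde g\mapsto\tilde g^{-1}\,{}^{x_j}\tilde g$ descends to a $K$-morphism $h_j:\GG\to\tG$. It lifts the commutator with $x_j$, and $h_j(1)=1$.

\begin{lemma}\label{constant}
There is a non-zero $c\in\fa_1$ such that the following hold for all $k\geq0$.
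\begin{enumerate}[(i)]
\item $cL_k\subseteq\fa_kL$ and $c\Lambda\subseteq\Mat_m(C)$.
\item If $J\subseteq\fa_1$ is an ideal and $1+X\in\Gamma_0(J)$, then $X-\pi X\in c^{-1}J^2L$.
\item If $Y\in c\,\fa_k\pi(L)$ and $1\leq l\leq m$, then some $\theta\in\MM^k$ acts on $\tg$ as $Z\mapsto\lambda_l(Z)Y$.
\item Let $g\in G$, and suppose that the entries of $g-1$ generate an ideal $I$ of $C$. Then $h_j(g)-1\in c^{-1}IL$ for all $j$, and
\[
cI\subseteq I^2+\sum_{j,l}C\,\lambda_l\big(h_j(g)-1\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each condition survives when $c$ is replaced by a non-zero multiple, so we treat them separately. Part (i) is clear, and (iii) follows from Lemma \ref{lower}.

The tangent space of the closed subvariety $\tG\subseteq\B$ at $1$ is $\tg$. So there is a polynomial map $Q:\B\to\B$, with no terms of degree less than $2$, such that $X-\pi X=Q(X)$ whenever $1+X\in\tG$. Clearing denominators gives (ii).

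The coordinates of $h_j(g)-1$ are polynomials without constant term in the entries of $g-1$. This gives the first assertion of (iv). Now consider the morphism $\GG\to V^d$ with coordinates $\lambda_l(h_j(g)-1)$. Its differential at $1$ is
\[
Z\longmapsto\big((\Ad x_j-1)Z\big)_j .
\]
A vector in the kernel is fixed by $G$, hence by $\GG$, and so is zero. The functions $\lambda_l(h_j(g)-1)$ therefore span the cotangent space of $\GG$ at $1$. Thus each entry of $g-1$, as a function on $\GG$, is a $K$-linear combination of them plus a polynomial in the entries of $g-1$ with no terms of degree less than $2$. Clearing denominators finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{deep}(iii)}

Take $b:=c^8$, and let $M$ be the normal closure in $G$ of elements $g_1,\dots,g_r\in G\cap(1+b\Lambda)$. We will show that
\begin{equation}\label{goal}
\log_p|M:M_{(k)}|\leq r(k+1)^e
\end{equation}
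with $e$ independent of $r$ and of the $g_i$. This suffices, because normal generators of a section can be lifted.

Let $I\subseteq c^7C$ be the ideal generated by the entries of all the $g_i-1$, and put $J:=c^{-1}I$. Then $J\subseteq c^6C$, and $J$ is generated by $rm^2$ elements. List the elements $h_j(g_i)$ as $1+X_\nu$ for $1\leq\nu\leq rd$. By Lemma \ref{constant}(iv) they lie in $\Gamma_0(J)$. Since $I^2\subseteq\fa_1\,cI$, the same lemma and Nakayama's lemma give
\begin{equation}\label{level}
c^2J=cI\subseteq\sum_{\nu,l}C\,\lambda_l(X_\nu).
\end{equation}

Let $\tM\subseteq\Gamma_0(J)$ be the closed subgroup generated by the $G$-translates of the $1+X_\nu$. Put $\tM_{(0)}=\tM$, and let $\tM_{(k+1)}$ be generated by the elements $h^p$ and $h^{-1}\,{}^xh$ with $h\in\tM_{(k)}$ and $x\in G$. The isogeny is given by polynomials, so it is continuous on $\tM$. It maps $\tM$ onto $[M,G]$ and $\tM_{(k)}$ into $M_{(k)}$.

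\begin{lemma}\label{linearise}
Given $\theta_\nu\in\MM^k$, there is $h\in\tM_{(k)}$ with
\[
h\equiv1+\sum_\nu\theta_\nu\cdot X_\nu\pmod{J^2L_k}.
\]
\end{lemma}

\begin{proof}
Let $S_k$ be the set of $Z\in JL_k$ such that $1+Z$ is congruent modulo $J^2L_k$ to an element of $\tM_{(k)}$. By \eqref{filtration} and compactness, it is a closed $G$-stable additive subgroup.

Let $Z\in S_k$, and let $h=1+Z'$ be a corresponding element of $\tM_{(k)}$. For $x\in G$, \eqref{filtration} gives
\begin{align*}
h^{-1}\,{}^xh&=1+h^{-1}\big((x-1)\cdot Z'\big)\equiv1+(x-1)\cdot Z\pmod{J^2L_{k+1}},\\
h^p&\equiv1+pZ\pmod{J^2L_{k+1}}.
\end{align*}
In the second line we use $p\in\fa_1$ and $(Z')^p\in J^3L_k\subseteq J^2L_{k+1}$. Thus $\MM\cdot S_k\subseteq S_{k+1}$. Since every $X_\nu$ lies in $S_0$, the lemma follows.
\end{proof}

\begin{proposition}\label{sandwich}
We have $\Gamma_k(c^4J)\subseteq\tM_{(k)}$ for all $k\geq0$.
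\end{proposition}

\begin{proof}
Let $1+Y\in\Gamma_k(c^4J)$. Then $Y\in c^3J\fa_kL$ by Lemma \ref{constant}(i). By \eqref{level} we can write
\[
\pi Y=\sum_{\nu,l}\lambda_l(X_\nu)\,Y_{\nu l}\qquad\text{with }Y_{\nu l}\in c\,\fa_k\pi(L).
\]
Lemma \ref{constant}(iii) then provides $\theta_\nu\in\MM^k$ such that $\pi Y=\sum_\nu\theta_\nu\cdot\pi X_\nu$. Applying Lemma \ref{constant}(ii) to the ideals $c^3J\fa_k$ and $J$, we find
\[
Y-\pi Y\in J^2L_k,\qquad\theta_\nu\cdot(X_\nu-\pi X_\nu)\in c^{-1}J^2L_k .
\]
So by Lemma \ref{linearise} some $h\in\tM_{(k)}$ is congruent to $1+Y$ modulo $c^{-1}J^2L_k$. As $J\subseteq c^6C$ and $c\in\fa_1$,
\[
c^{-1}J^2L_k\subseteq c^5JL_k\subseteq c^4JL_{k+1}.
\]
Hence $h^{-1}(1+Y)\in\Gamma_{k+1}(c^4J)$.

We have shown that $\Gamma_k(c^4J)\subseteq\tM_{(k)}\Gamma_{k+1}(c^4J)$ for every $k$. Iterating, $\Gamma_k(c^4J)\subseteq\tM_{(k)}\Gamma_{k'}(c^4J)$ for all $k'\geq k$. The result follows because $\tM_{(k)}$ is closed.
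\end{proof}

It remains to count. By Proposition \ref{sandwich},
\[
|M:M_{(k)}|\leq\big|M:M_{(k)}[M,G]\big|\cdot\big|\tM:\tM_{(k)}\Gamma_0(c^4J)\big|\cdot\big|\Gamma_0(c^4J):\Gamma_k(c^4J)\big| .
\]
The first factor is at most $p^{rk}$.

Since $J^2\subseteq c^4J$, the map $1+X\mapsto X$ identifies $\tM/\Gamma_0(c^4J)$ with the submodule of $JL/c^4JL$ generated by the $rd$ elements $X_\nu$. The ring $\Z[G]$ acts on it through its image in $\End\B$. So Lemma \ref{modules} bounds the logarithm of the second factor by $rd(k+1)^{e'}$, with $e'$ independent of $J$.

The third factor is at most $|JL/\fa_1^kJL|$. If $L$ is generated by $t$ elements, this is at most $|C/\fa_1^k|^{rm^2t}$. By the Hilbert--Samuel theorem, $\log_p|C/\fa_1^k|$ is bounded by a polynomial in $k$. This proves \eqref{goal}, and with it Theorem \ref{deep}.\hfill$\Box$

\section{Proof of the main theorem}

We first reduce to a single group over a domain. Let $G\subseteq GL_n(A)$ be as in the main theorem, and let $B$ be a finite local continuous quotient of $A$. Such quotients separate the points of $A$.

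If $B$ has residue characteristic $p$, the image of $G$ in $GL_n(B/\m_B)$ is unipotent. It has $d$ generators, class less than $n$ and exponent less than $pn$, so its order is bounded. If the residue characteristic is not $p$, the image of $G$ in $GL_n(B)$ embeds in $GL_n(B/\m_B)$. It is monomial over an algebraic closure, and so has an abelian normal subgroup of index at most $n!$.

Intersect all open normal subgroups of $G$ up to a suitable index. We obtain an open normal subgroup $H$, of index bounded in terms of $p,n,d$, whose image is trivial modulo $\m_B$ in the first case and abelian in the second. It is generated by $d'$ elements, where $d'$ depends only on $p,n,d$.

Let $Y_1,\dots,Y_{d'}$ be $n\times n$ matrices whose entries are independent power series variables over $\Z_p$, and let $\Phi$ be the pro-$p$ group generated by the $1+Y_i$. Every pro-$p$ relation among the $1+Y_i$ holds among the generators of $H$ in each $GL_n(B)$. In residue characteristic $p$ this follows by specialisation. In the other case it follows because such a relation has all exponent sums zero, as one sees by specialising to scalar matrices.

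Thus $H$ is a quotient of $\Phi$, which depends only on $p,n,d$. By Proposition \ref{closure}(iv), the main theorem is a consequence of the following statement applied to $\Phi$.

\begin{proposition}\label{domain case}
Let $G$ be a finitely generated pro-$p$ group, and let $\rho:G\to GL_n(\Omega)$ be continuous over a coefficient ring $A$. Then $\rho(G)$ is tame.
\end{proposition}

Call $\rho$ \emph{wild} if $\rho(G)$ is not tame, and write $\delta(\rho)$ for the dimension of the Zariski closure of $\rho(G)$.

\begin{claim}\label{claim}
If $\rho$ is wild and continuous over $A$, then some open subgroup of $G$ has a wild basic representation $\rho^\flat$, continuous over $A$, with $\delta(\rho^\flat)\leq\delta(\rho)$. If equality holds and $\rho$ is tight over $A$, then $\rho^\flat$ is tight over $A$.
\end{claim}

Granting the claim for the moment, suppose that Proposition \ref{domain case} fails. Let $\delta$ be the least value of $\delta(\rho)$ among all counterexamples, with $G$, $n$, $\Omega$ and $A$ all allowed to vary. By the claim and Theorem \ref{deep}(i), there is a wild basic $\rho$ with $\delta(\rho)=\delta$ that is tight over some coefficient ring $A$. Choose such a pair with $\dim A$ minimal.

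Identify $G$ with $\rho(G)$, and take $C$, $\Lambda$ and $b$ from Theorem \ref{deep}. Then $\dim C=\dim A$, and $G\cap(1+b\Lambda)$ is tame.

Let $\fp$ be a minimal prime over $bC$. Choose a valuation ring $O$ of $\Omega$ containing $C$ with centre $\fp$. Its residue field $\Omega'$ is algebraically closed. As in section 3, we may conjugate $\Lambda$ into $\Mat_m(O)$. Reduction gives a $C$-algebra homomorphism
\[
\rho_\fp:\Lambda\to\Mat_m(\Omega').
\]
Its restriction to $G$ is continuous over $C/\fp$, and has two further properties.
\begin{itemize}
\item It is tight over $C/\fp$. Indeed, eigenvalues reduce to eigenvalues, so a unipotent prime of $\overline{C/\fp}$ pulls back to a unipotent prime of $\overline C$.
\item We have $\delta(\rho_\fp)\leq\delta$. Indeed, consider the matrix of values on $G$ of the monomials of degree at most $j$ in the entries. Its rank is the value at $j$ of the affine Hilbert function of the Zariski closure, and rank cannot increase on reduction.
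\end{itemize}
If $\rho_\fp$ were wild, then minimality of $\delta$ would force $\delta(\rho_\fp^\flat)=\delta(\rho_\fp)=\delta$. By the claim, $\rho_\fp^\flat$ would be tight over $C/\fp$. This contradicts the choice of $A$, since $\dim C/\fp<\dim A$. Hence every $\rho_\fp(G)$ is tame.

Let $\mathfrak N\supseteq b\Lambda$ be the intersection of the kernels in $\Lambda$ of the finitely many $\rho_\fp$. By Proposition \ref{closure}(iii), the group $G/(G\cap(1+\mathfrak N))$ is tame.

Since $C$ is normal, characteristic polynomials of elements of $\Lambda$ have coefficients in $C$. For an element of $\mathfrak N$ the non-leading coefficients lie in $\bigcap\fp=\sqrt{bC}$. So $\mathfrak N/b\Lambda$ is a nil ideal in a Noetherian ring, and is nilpotent by Levitzki's theorem. The groups $G\cap(1+\mathfrak N^i+b\Lambda)$ therefore form a finite series ending at $G\cap(1+b\Lambda)$. Its factors are abelian, and as $G$-modules they are subquotients of $\Lambda$ under conjugation. They are tame by Proposition \ref{closure}(i). Proposition \ref{closure}(ii) now shows that $G$ is tame, a contradiction.

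This proves Proposition \ref{domain case} and the main theorem, subject to the claim.

\begin{proof}[Proof of Claim \ref{claim}]
Identify $G$ with $\rho(G)$. The identity component of the Zariski closure meets $G$ in an open normal subgroup. Restricting to it preserves wildness, by Proposition \ref{closure}(iv). It also leaves the set of unipotent primes unchanged, because the index is a power of $p$ and these primes contain $p$. We may therefore assume that the Zariski closure $\HH$ is connected.

Let $\mathbf U$ be its unipotent radical. Choose an $\HH$-composition series of $\Omega^n$, and let $\mathfrak n_i$ be the space of endomorphisms lowering this series by at least $i$ steps. Intersecting $G\cap\mathbf U$ with the groups $1+\mathfrak n_i$ gives a finite series whose factors embed equivariantly in the $\mathfrak n_i/\mathfrak n_{i+1}$. So $G\cap\mathbf U$ is tame.

The kernel of the map from $\HH/\mathbf U$ to its adjoint group is central, so it too contributes a tame section. By Proposition \ref{closure}(ii) and (iii), the image of $G$ in some simple factor $\GG$ of that adjoint group is not tame. Let $\rho^\flat$ be the corresponding basic representation. It is continuous over $A$, and $\delta(\rho^\flat)\leq\delta(\rho)$.

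Suppose that the dimensions are equal, so that $\HH$ is almost simple with adjoint group $\GG$. Let $\fq$ be unipotent for $\rho^\flat$, and let $\alpha$ be an eigenvalue of some $\rho(g)$. Every weight of $\HH$ has a positive multiple in the root lattice, and all roots are weights of $V$. So a positive power of $\alpha$ is a product of eigenvalues of $\rho^\flat(g)$. Thus $\alpha^{p^aq}\equiv1\pmod\fq$ for some $a\geq0$ and some $q$ prime to $p$.

Put $\beta:=\alpha^{p^a}$. It is congruent to $1$ modulo the maximal ideal of $\overline A$, so $1+\beta+\dots+\beta^{q-1}$ is a unit. Hence $\beta\equiv1\pmod\fq$, and then $\alpha\equiv1\pmod\fq$ because $p\in\fq$. So $\fq$ is unipotent for $\rho$, and tightness passes to $\rho^\flat$.
\end{proof}

\begin{remark}\label{limits}
The degree of growth cannot be bounded in terms of $p$ and $n$ alone. The first congruence subgroup $G$ of $SL_2(\F_p[[t_1,\dots,t_s]])$ has $3s$ generators, and $\log_p|G:G_{(k)}|$ grows like $k^s$. Our proof does not give an explicit value of $e$.

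The hypothesis $p\geq5$ enters through Theorem \ref{lie}. In characteristics $2$ and $3$ the module $V$ can be reducible, because of the special isogenies. We have not proved the theorem for those primes.
\end{remark}

\begin{remark}\label{application}
Let $G$ and $e$ be as in the main theorem.

First let $Q$ be a nilpotent quotient of $G$ of class at most $k$. We use the formula
\[
Q_{(k)}=\prod_{i=1}^{k+1}\gamma_i(Q)^{p^{k+1-i}}
\]
of \cite[VIII.1.5]{HB}. It gives $Q_{(k)}=Q_{(k-1)}^{\,p}$, so $Q_{(k-1)}$ is powerful with Frattini subgroup $Q_{(k)}$. The rank of a finitely generated powerful pro-$p$ group equals its minimal number of generators \cite[Theorem 3.8]{DDMS}. Hence every closed subgroup of $Q$ is generated by at most $\log_p|Q:Q_{(k)}|\leq(d+k)^e$ elements. In particular this bounds the rank of $\gamma_k(G)/\gamma_{k+1}(G)$.

Next let $d_k$ be the dimension of the $k$-th factor of the Zassenhaus series of $G$. The $(k+1)$-st term of that series contains $G_{(k)}$, so $d_k\leq(d+k)^e$. If $I$ is the augmentation ideal of $\F_p[[G]]$, Jennings' formula \cite[Chapter 12]{DDMS} reads
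\[
\sum_{k\geq0}\dim(I^k/I^{k+1})\,z^k=\prod_{k\geq1}\Big(\frac{1-z^{pk}}{1-z^k}\Big)^{d_k}.
\]
At $z=\exp(-\epsilon)$ the logarithm of the product is $O(\epsilon^{-e-1})$. Taking $\epsilon=k^{-1/(e+2)}$, we obtain
\[
\dim I^k/I^{k+1}\leq\exp\big(O(k^{(e+1)/(e+2)})\big).
\]
\end{remark}

\end{document}
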